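\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\si}{\sigma}
\newcommand{\la}{\lambda}
\newcommand{\ph}{\varphi}
\newcommand{\ep}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Uniqueness without convexity]{Uniqueness in the Christoffel--Minkowski problem without convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Christoffel--Minkowski problem; Hessian equation; Alexandrov--Fenchel inequality}

\begin{abstract}
We prove that the Christoffel--Minkowski equation $\si_k(\nabla^2u+ug)=\ph$ on $\bbS^n$ has exactly one admissible solution, up to linear functions, for every smooth positive $\ph$ with vanishing first moments. Uniqueness was known only under a sign condition on the solution. The main step is an Alexandrov--Fenchel inequality for $k$-convex functions of arbitrary sign, which we obtain by lifting a concave envelope to a hemisphere of one dimension higher.
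\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $n\geq2$ and $1\leq k\leq n$. Given a positive function $\ph\in C^\infty(\bbS^n)$, the Christoffel--Minkowski equation is
\begin{equation}\label{CM}
\si_k(W[u])=\ph,\qquad W[u]:=\nabla^2u+ug.
\end{equation}
Here $g$ and $\nabla$ are the metric and the connection of the round sphere, and $\si_k$ is the $k$-th elementary symmetric function of the eigenvalues. If $u$ is the support function of a convex body, these eigenvalues are its principal radii of curvature. Adding a linear function to $u$ does not change $W[u]$, and a solution can exist only if
\begin{equation}\label{moments}
\int_{\bbS^n}x\,\ph(x)\,d\omega=0.
\end{equation}

The natural class for \eqref{CM} is larger than that of support functions. A function $u\in C^2(\bbS^n)$ is called \emph{admissible}, or $k$-convex, if
\[
\si_j(W[u])>0\qquad\text{for }1\leq j\leq k.
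\]
Guan, Ma and Zhou \cite{GMZ} proved by degree theory that an admissible solution exists whenever \eqref{moments} holds. Uniqueness is classical for $k=1$ and $k=n$. For $1<k<n$ it has been proved under a non-negativity assumption on the solution \cite{GMZ,GMTZ}, and admissible functions need not have a non-negative translate; see Remark~\ref{example}. To our knowledge, the general case has remained open. We settle it here.

\begin{thm}[Uniqueness]\label{main}
Let $1\leq k\leq n$ and let $0<\ph\in C^\infty(\bbS^n)$ satisfy \eqref{moments}. Then \eqref{CM} has exactly one admissible solution $u_\ph$ that is $L^2$-orthogonal to the linear functions. It is smooth, and every admissible solution is the sum of $u_\ph$ and a linear function.
\end{thm}

The theorem rests on an inequality for the symmetric multilinear form
\[
V(u_0,u_1,\dots,u_k):=\int_{\bbS^n}u_0\,\si_k(W[u_1],\dots,W[u_k])\,d\omega,
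\]
in which $\si_k$ has been polarized. We write $u[j]$ for $j$ copies of $u$, and
\[
V(u):=V(u[k+1]),\qquad Q_u(v,w):=V(v,w,u[k-1]).
\]

\begin{thm}[Alexandrov--Fenchel inequality]\label{AF}
Let $u\in C^2(\bbS^n)$ be admissible. If $v,w\in C^2(\bbS^n)$ and $Q_u(w,w)>0$, then
\[
Q_u(v,w)^2\geq Q_u(v,v)\,Q_u(w,w).
\]
Equality holds if and only if $v-aw$ is linear for some $a\in\bbR$. In particular, the kernel of the linearization of \eqref{CM} at $u$ consists of the linear functions.
\end{thm}

No assumption is made on the sign of $u$ or of $V(u)$. One may always take $w=1$.

Nondegeneracy also lets us compute $u_\ph$ from $\ph$. Write $\ph=\binom nk(1+f)$, and let $G$ be the inverse of $\Delta+n$ on the functions orthogonal to the linear ones. Put $w_1=\frac nk Gf$ and, for $m\geq2$,
\begin{equation}\label{recursion}
w_m=-\sum_{j=2}^k\frac{\binom{n-j}{k-j}}{\binom{n-1}{k-1}}\sum_{\substack{m_1+\dots+m_j=m\\ m_i\geq1}}G\,\si_j(W[w_{m_1}],\dots,W[w_{m_j}]).
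\end{equation}

\begin{cor}\label{criterion}
Under the assumptions of Theorem~\ref{main},
\begin{equation}\label{formula}
u_\ph=1+\lim_{\delta\downarrow0}\sum_{m=1}^\infty\frac{w_m}{\Gamma(1+\delta m)},
\end{equation}
where $\Gamma$ is Euler's function. The measure $\binom nk^{-1}\ph\,d\omega$ is the $k$-th area measure of a convex body if and only if $W[u_\ph]\geq0$. In that case $u_\ph$ is the support function of a translate of the body.
\end{cor}

We next place these results among earlier work and describe the method.

\subsection*{Christoffel--Minkowski problem}
The problem is to characterize the $k$-th area measures of convex bodies; see \cite[Ch.~8]{Schneider}. For $k=n$, admissibility means convexity, and \eqref{moments} is sufficient. For $k=1$, Firey \cite{Firey} and Berg \cite{Berg} wrote down the unique solution of the linear equation and required it to be convex. Corollary~\ref{criterion} is a statement of this type for every $k$, and it reduces to theirs when $k=1$, because then $w_m=0$ for $m\geq 2$.

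For $1<k<n$, Guan and Ma \cite{GM} found that convexity of the $1$-homogeneous extension of $\ph^{-1/k}$ is a sufficient condition; see also \cite{STW}. Bryan, Ivaki and Scheuer \cite{BIS} recovered this theorem with a constrained curvature flow. They identify the limit of the flow by the Alexandrov--Fenchel--Jessen uniqueness theorem for convex bodies, of which Theorem~\ref{main} is the counterpart in the whole admissible class. Bodies of revolution were treated completely in \cite{BHO,MU}.

\subsection*{Alexandrov--Fenchel inequalities}
For support functions, $V$ is a multiple of a mixed volume with $n-k$ copies of the unit ball, and Theorem~\ref{AF} is classical. Guan, Ma, Trudinger and Zhu \cite{GMTZ} extended it to admissible functions under a positivity assumption. They also allow distinct reference functions, which we do not. Another extension beyond convex bodies is due to Brauner and Ortega-Moreno \cite{BO}. The analytic proofs going back to Hilbert, see \cite{SvH}, integrate a pointwise inequality against the weight $u$, and this is where the sign of $u$ is needed.

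We instead regard $\bbS^n$ as the boundary of a hemisphere in $\bbS^{n+1}$ and integrate against the height function. This requires an extension $U$ of $u$ such that the Hessian of $\si_{k+1}$ at $W[U]$ has only one positive direction. The usual way to ensure this is $(k+1)$-convexity of $U$, but that would force $V(u)>0$; see \eqref{flux}. The proof has two new ingredients that avoid this obstruction.
\begin{enumerate}
\item The Hessian of $\si_{k+1}$ has only one positive direction at every matrix whose restrictions to all hyperplanes are $k$-positive, even where $\si_{k+1}<0$.
\item The concave envelope of $u$ in the unit ball, viewed as a function on the hemisphere, has $W[U]$ in this larger cone.
\end{enumerate}
Proving a boundary inequality by solving a linear problem in the interior is Reilly's method \cite{Reilly}, used for Brunn--Minkowski inequalities in \cite{KM}. For the passage from pointwise to global Hodge index inequalities see \cite{Gromov,Xiao}. The cone in (1) appears in the theory of subsolutions \cite{Sz}, and the analysis of an envelope at its contact points follows the idea of \cite{ALL}.

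\subsection*{Outline}
Section~\ref{prelim} fixes notation and records two integral formulas. Sections~\ref{algebra} and~\ref{extension} contain the ingredients (1) and (2). In Section~\ref{sec:AF} we prove Theorem~\ref{AF} and deduce a Brunn--Minkowski inequality. Theorem~\ref{main} and formula \eqref{formula} are proved in Section~\ref{sec:unique}, and the rest of Corollary~\ref{criterion} in Section~\ref{completion}.

\section{Basic conventions and integral formulas}\label{prelim}

We put $\si_0=1$ and $\si_{-1}=0$. For a vector $\la$, the symbols $(\la|i)$ and $(\la|ij)$ denote $\la$ with the indicated entries deleted. The G\aa rding cone $\Gamma_k$ consists of the symmetric matrices, or vectors of eigenvalues, with $\si_1,\dots,\si_k>0$. We use the following facts from \cite{Garding,CNS}.

The set $\Gamma_k$ is an open convex cone. It is the component of $\{\si_k>0\}$ containing the identity $I$, and it is preserved by adding non-negative matrices. The function $\si_k^{1/k}$ is concave on $\Gamma_k$. With $\si_k^{ij}=\partial\si_k/\partial A_{ij}$, every unit vector $e$ satisfies
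\begin{equation}\label{restriction}
\si_k^{ij}(A)e_ie_j=\si_{k-1}(A|_{e^\perp}).
\end{equation}
If $A\in\Gamma_k$, then $A|_{e^\perp}\in\Gamma_{k-1}$, so $\si_k^{ij}(A)$ is positive definite. Moreover, for every symmetric $N$ there are real numbers $\mu_i$ with
\[
\si_k(A+tN)=\si_k(A)\prod_{i=1}^k(1+t\mu_i).
\]

\begin{lemma}\label{strict}
Let $k\geq2$ and $A\in\Gamma_k$. If $N\neq0$ and $d\si_k(A)N=0$, then $d^2\si_k(A)(N,N)<0$.
\end{lemma}

\begin{proof}
We have $\sum\mu_i=0$, so the second derivative equals $-\si_k(A)\sum\mu_i^2$. If all $\mu_i$ vanished, the line $A+tN$ would lie in $\Gamma_k\subset\Gamma_2=\{B:|B|<\tr B\}$. This cone contains no line.
\end{proof}

On a round sphere of any dimension, $W[u]$ is a Codazzi tensor, and hence $\si_j^{ab}(W[u])$ is divergence free for smooth $u$. It follows that $V$ is symmetric in all its arguments, and by approximation this holds for $C^2$ functions. The linearization of \eqref{CM},
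\[
L_uv=\si_k^{ij}(W[u])\,W[v]_{ij},
\]
is therefore formally self-adjoint, and
\begin{equation}\label{Q}
Q_u(v,w)=\frac1k\int_{\bbS^n}wL_uv,\qquad Q_u(v,1)=\frac{n-k+1}{k}\int_{\bbS^n}v\,\si_{k-1}(W[u]).
\end{equation}
In particular $Q_u(1,1)>0$ for admissible $u$.

Points of $\bbS^{n+1}$ are written $(x,\rho)$ with $x\in\bbR^{n+1}$. We identify $\bbS^n$ with the equator $\{\rho=0\}$ and set $\bbS^{n+1}_+=\{\rho\geq0\}$. The notation $W[\,\cdot\,]$ is used on both spheres. The equator is totally geodesic, so if $u=U|_{\bbS^n}$, then $W[u]$ is the tangential part of $W[U]$.

\begin{lemma}\label{Green}
Let $U,Z\in C^\infty(\bbS^{n+1}_+)$ have boundary values $u,z$. For $1\leq j\leq n+1$,
\begin{equation}\label{green}
\int_{\bbS^{n+1}_+}\rho\,\si_j^{ab}(W[U])\,W[Z]_{ab}=\int_{\bbS^n}z\,\si_{j-1}(W[u]).
\end{equation}
In particular,
\begin{equation}\label{flux}
(k+1)\int_{\bbS^{n+1}_+}\rho\,\si_{k+1}(W[U])=V(u).
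\end{equation}
\end{lemma}

\begin{proof}
Let $T=(\si_j^{ab}(W[U]))$. Since $\nabla^2\rho=-\rho g$, the integrand on the left of \eqref{green} is the divergence of $T(\rho\nabla Z-Z\nabla\rho)$. On the equator $\rho=0$, the outward normal is $-\nabla\rho$, and $T(\nabla\rho,\nabla\rho)=\si_{j-1}(W[u])$ by \eqref{restriction}. For \eqref{flux} take $j=k+1$ and $Z=U$.
\end{proof}

\begin{rem}\label{example}
Let $k<n$ and $0<\delta<\ep<(n-k)/n$. The ellipsoid with support function
\[
h=(x_1^2+\dots+x_n^2+\delta^2x_{n+1}^2)^{1/2}
\]
has $n-1$ radii equal to $1/h\geq1$. Thus $u=h-\ep$ satisfies, in a principal frame,
\[
W[u]\geq\diag(1-\ep,\dots,1-\ep,-\ep)\in\Gamma_k.
\]
So $u$ is admissible. It is negative at both points $\pm e_{n+1}$, and no linear function can be added to make it non-negative.
\end{rem}

\section{Algebraic estimate}\label{algebra}

Let $E_k$ be the set of symmetric $(n+1)\times(n+1)$ matrices $A$ such that
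\[
A|_{e^\perp}\in\Gamma_k\qquad\text{for all unit vectors }e.
\]
It is an open convex cone, invariant under orthogonal conjugation and under adding non-negative matrices.

\begin{lemma}\label{cone}
Let $A$ have eigenvalues $\Lambda,\la_1,\dots,\la_n$, where $\Lambda\geq\max_i\la_i$. Then $A\in E_k$ if and only if $\la=(\la_1,\dots,\la_n)\in\Gamma_k$. Moreover, $E_k\subset\Gamma_k$.
\end{lemma}

\begin{proof}
For necessity, let $e$ be an eigenvector for $\Lambda$. Conversely, by interlacing, the ordered eigenvalues of any $A|_{e^\perp}$ are termwise at least those of $\la$. Finally, $\la\in\Gamma_k$ gives $\Lambda>0$, so $\si_j(A)=\si_j(\la)+\Lambda\si_{j-1}(\la)>0$ for $j\leq k$.
\end{proof}

For $\la\in\Gamma_k\subset\bbR^n$ denote the gradient and the Hessian of $\si_k$ by
\[
T_i=\si_{k-1}(\la|i)>0,\qquad K_{ij}=\si_{k-2}(\la|ij)\quad(i\neq j),\qquad K_{ii}=0.
\]
Then
\begin{equation}\label{TK}
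T_i=\si_{k-1}(\la|ij)+\la_jK_{ij}\qquad(i\neq j).
\end{equation}
We write $K(v,w)=\sum K_{ij}v_iw_j$, and $\la v$ for the vector with entries $\la_iv_i$.

\begin{lemma}\label{key}
Let $\la\in\Gamma_k$ and $\Lambda\geq\max_i\la_i$. If $\sum T_iv_i=0$, then
\[
K(v,\Lambda v-\la v)\leq0.
\]
\end{lemma}

\begin{proof}
For $k=1$ we have $K=0$, so let $k\geq2$. By Lemma~\ref{strict}, $-K$ is an inner product on $T^\perp=\{v:\sum T_iv_i=0\}$. By \eqref{TK},
\[
(\la_j-\la_i)K_{ij}=T_i-T_j\qquad\text{for all }i,j.
\]
Multiplying by $v_iw_j$ and summing gives
\begin{equation}\label{symmetric}
K(v,\la w)=K(\la v,w)\qquad\text{for }v,w\in T^\perp.
\end{equation}
Euler's identities read $\sum T_i\la_i=k\si_k(\la)>0$ and $\sum_jK_{ij}\la_j=(k-1)T_i$. Hence $\bbR^n=T^\perp\oplus\bbR\la$, and this splitting is $K$-orthogonal. For $v\in T^\perp$ let
\[
Jv=\la v-c(v)\la
\]
be the component of $\la v$ in $T^\perp$. Then $K(w,Jv)=K(w,\la v)$ for $w\in T^\perp$, and by \eqref{symmetric} the operator $J$ is self-adjoint with respect to $-K$. It remains to show that no eigenvalue of $J$ exceeds $\Lambda$.

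Suppose that $Jv=\zeta v$ with $v\neq0$ and $\zeta>\Lambda$. Then $(\la_i-\zeta)v_i=c(v)\la_i$ for all $i$, so $c(v)\neq0$. The condition $\sum T_iv_i=0$ now yields
\[
0=\zeta\sum_i\frac{T_i\la_i}{\zeta-\la_i}=\sum_iT_i\la_i+\sum_i\frac{T_i\la_i^2}{\zeta-\la_i}>0,
\]
a contradiction.
\end{proof}

\begin{prop}\label{pointwise}
Let $A\in E_k$. If $N$ is symmetric and $d\si_k(A)N=0$, then
\[
d^2\si_{k+1}(A)(N,N)\leq0.
\]
\end{prop}

\begin{proof}
Put $B=d^2\si_{k+1}(A)$. We first show that $B\leq0$ on some hyperplane. We may assume $A=\diag(\Lambda,\la_1,\dots,\la_n)$ as in Lemma~\ref{cone}, with indices $a,b\in\{0,\dots,n\}$ and $i,j\in\{1,\dots,n\}$. For any symmetric $M$,
\[
B(M,M)=\sum_{a\neq b}\si_{k-1}(A|ab)\,(M_{aa}M_{bb}-M_{ab}^2).
\]
The coefficients are positive, because $(A|a)\in\Gamma_k$ for each $a$. Put $v_i=M_{ii}$ and assume $\sum T_iv_i=0$. Dropping the terms $M_{ab}^2$ and using \eqref{TK}, we find
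\begin{align*}
B(M,M)&\leq2M_{00}\sum_iT_iv_i+\sum_{i\neq j}\big(\si_{k-1}(\la|ij)+\Lambda K_{ij}\big)v_iv_j\\
&=\sum_{i\neq j}T_iv_iv_j+\sum_{i,j}K_{ij}v_i(\Lambda-\la_j)v_j\\
&=-\sum_iT_iv_i^2+K(v,\Lambda v-\la v).
\end{align*}
This is non-positive by Lemma~\ref{key}. Thus $B$ is not positive definite on any two-dimensional subspace.

Now $d\si_{k+1}(A)I=(n+1-k)\si_k(A)$, and therefore
\begin{align*}
B(I,N)&=(n+1-k)\,d\si_k(A)N=0,\\
B(I,I)&=(n+1-k)(n+2-k)\si_{k-1}(A)>0.
\end{align*}
If $B(N,N)>0$, then $B$ is positive definite on the span of $I$ and $N$, which is impossible.
\end{proof}

\section{Extension to a hemisphere}\label{extension}

Let $u\in C^2(\bbS^n)$ be admissible. Its concave envelope on the closed unit ball of $\bbR^{n+1}$ is
\[
\hat u(x)=\max\Big\{\sum_ia_iu(y_i):y_i\in\bbS^n,\ a_i\geq0,\ \sum_ia_i=1,\ \sum_ia_iy_i=x\Big\}.
\]
The maximum is attained by Carath\'eodory's theorem. The function $\hat u$ is concave and equals $u$ on $\bbS^n$. Define
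\[
U(x,\rho)=\hat u(x),\qquad(x,\rho)\in\bbS^{n+1}.
\]

\begin{prop}\label{dome}
We have $U\in C^{1,1}(\bbS^{n+1})$, and $W[U]\in E_k$ almost everywhere.
\end{prop}

\begin{proof}
At each point we touch $U$ from above and from below by $C^2$ functions whose Hessians at that point are uniformly bounded. Let $\Lambda_0$ be the maximum over $\bbS^n$ of the largest eigenvalue of $W[u]$.

An affine function $\ell(x)=\Lambda+\ip zx$ satisfies $W[\ell]=\Lambda g$ on both spheres. If $f=\ell-u$ vanishes to first order at $y\in\bbS^n$, then along every unit speed geodesic $\gamma$ of $\bbS^n$ starting at $y$,
\begin{equation}\label{ode}
f(\gamma(\theta))=\int_0^\theta\sin(\theta-s)\big(\Lambda-W[u](\dot\gamma,\dot\gamma)\big)\,ds.
\end{equation}

\emph{Step 1: points of the equator.} Given $y\in\bbS^n$, take $\Lambda=\Lambda_0$ and choose $z$ so that $f$ vanishes to first order at $y$. By \eqref{ode}, $f\geq0$ on $\bbS^n$. Hence $\ell\geq U$, with equality at $(y,0)$. Near the equator, $U$ is bounded from below by the $C^2$ function
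\[
\frac{1+|x|}2\,u\Big(\frac x{|x|}\Big)+\frac{1-|x|}2\,u\Big(-\frac x{|x|}\Big),
\]
with equality on the equator. In particular $U$ is continuous there. Elsewhere it is continuous because $\hat u$ is concave.

\emph{Step 2: touching from above off the equator.} Let $p=(x_0,\rho_0)$ with $\rho_0\neq0$, so that $|x_0|<1$. Choose an optimal representation $x_0=\sum a_iy_i$ with all $a_i>0$, and an affine function $\ell=\Lambda+\ip z\cdot\geq\hat u$ with $\ell(x_0)=\hat u(x_0)$. Then $f=\ell-u\geq0$ on $\bbS^n$ and $\sum a_if(y_i)=0$. So each $y_i$ is a zero and a minimum point of $f$, and
\begin{equation}\label{contact}
\nabla^2f(y_i)=\Lambda g-W[u](y_i)\geq0.
\end{equation}
At least two of the $y_i$ are distinct. Applying \eqref{ode} to a shortest geodesic between them shows that $\Lambda\leq\Lambda_0$. Thus $\ell$ touches $U$ from above at $p$, and $0<\Lambda\leq\Lambda_0$.

\emph{Step 3: touching from below off the equator.} Let $R_i$ be the reflection of $\bbR^{n+2}$ that exchanges $p$ and $Y_i=(y_i,0)$. It maps $T_p\bbS^{n+1}$ isometrically onto $T_{Y_i}\bbS^{n+1}=T_{y_i}\bbS^n\oplus\bbR$, and for $\xi\in T_p\bbS^{n+1}$,
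\[
R_i\xi=\xi+c_i(p-Y_i),\qquad c_i=\frac{\ip\xi{Y_i}}{1-\ip p{Y_i}}.
\]
Let a prime denote the projection to $\bbR^{n+1}$, and put $\bar c=\sum a_ic_i$. Define, linearly in $\xi$,
\[
\dot y_i=(R_i\xi)'=\xi'+c_i(x_0-y_i)\in T_{y_i}\bbS^n,\qquad\dot a_i=a_i(c_i-\bar c).
\]
Then
\begin{equation}\label{lift}
\sum_i\dot a_i=0,\qquad\sum_i(\dot a_iy_i+a_i\dot y_i)=\xi'.
\end{equation}

Consider the barycenter map $(a,y)\mapsto\sum a_iy_i$ on the manifold of positive weights with sum one and points of $\bbS^n$. Since $\rho_0\neq0$, the projection $q\mapsto q'$ is a chart of $\bbS^{n+1}$ near $p$. By \eqref{lift}, the map $\xi'\mapsto(\dot a,\dot y)$ is a right inverse of the differential of the barycenter map. Apply the inverse function theorem on a submanifold tangent to its image. We obtain smooth maps $a_i(q)>0$ and $y_i(q)\in\bbS^n$, defined for $q$ near $p$, with values $a_i,y_i$ and differentials $\dot a_i,\dot y_i$ at $p$, such that
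\[
\sum_ia_i(q)=1,\qquad\sum_ia_i(q)y_i(q)=q'.
\]
The $C^2$ function
\[
\Phi(q)=\sum_ia_i(q)\,u(y_i(q))=\ell(q')-\sum_ia_i(q)\,f(y_i(q))
\]
satisfies $\Phi\leq U$ and $\Phi(p)=U(p)$. As $f$ and $\nabla f$ vanish at each $y_i$, \eqref{contact} gives
\begin{align*}
W[\Phi](p)(\xi,\xi)&=\Lambda|\xi|^2-\sum_ia_i\big(\Lambda|\dot y_i|^2-W[u](y_i)(\dot y_i,\dot y_i)\big)\\
&=\sum_ia_i\,\big(W[u](y_i)\oplus\Lambda\big)(R_i\xi,R_i\xi).
\end{align*}
In the last step we used $|R_i\xi|=|\xi|$. By \eqref{contact}, $\Lambda$ is the largest eigenvalue of $W[u](y_i)\oplus\Lambda$, so this matrix lies in $E_k$ by Lemma~\ref{cone}. Since $E_k$ is convex and orthogonally invariant,
\[
W[\Phi](p)\in E_k.
\]
Moreover, $W[\Phi](p)$ is bounded independently of $p$.

\emph{Step 4: conclusion.} By Steps 1--3, $U$ is both semiconvex and semiconcave, hence of class $C^{1,1}$. At a point $p$ off the equator where $U$ is twice differentiable, $W[U](p)\geq W[\Phi](p)$, and so $W[U](p)\in E_k$.
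\end{proof}

\begin{cor}\label{smoothing}
There are $U_\ep\in C^\infty(\bbS^{n+1})$ with $W[U_\ep]\in E_k$ everywhere, such that $u_\ep=U_\ep|_{\bbS^n}$ converges uniformly to $u$ as $\ep\to0$ and $W[u_\ep]$ is uniformly bounded.
\end{cor}

\begin{proof}
Let $\chi_\ep$ be smooth probability densities on $SO(n+2)$ concentrating at the identity, and put
\[
U_\ep(p)=\ep+\int_{SO(n+2)}U(Op)\,\chi_\ep(O)\,dO.
\]
Then $W[U_\ep]-\ep g$ is an average of rotated copies of $W[U]$. It is therefore uniformly bounded and lies in the closure of $E_k$. Since $I$ lies in the open convex cone $E_k$, we get $W[U_\ep]\in E_k$.
\end{proof}

\section{Alexandrov--Fenchel inequality}\label{sec:AF}

\begin{lemma}\label{weak}
If $u\in C^2(\bbS^n)$ is admissible, then for all $v\in C^2(\bbS^n)$,
\begin{equation}\label{weakAF}
Q_u(v,1)^2\geq Q_u(v,v)\,Q_u(1,1).
\end{equation}
\end{lemma}

\begin{proof}
By density we may take $v$ smooth. Suppose first that $u$ is the boundary value of some $U\in C^\infty(\bbS^{n+1}_+)$ with $W[U]\in E_k$. Subtracting a constant from $v$, we may assume $Q_u(v,1)=0$, and we must show $Q_u(v,v)\leq0$.

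Since $E_k\subset\Gamma_k$, the self-adjoint operator
\[
\mathcal LZ=\si_k^{ab}(W[U])\,W[Z]_{ab}
\]
is uniformly elliptic on $\bbS^{n+1}_+$. The function $\rho$ solves $\mathcal L\rho=0$, is positive inside and vanishes on the boundary. It is thus the first Dirichlet eigenfunction, and it spans the Dirichlet kernel. If $Z_0$ is any smooth extension of $v$, then by \eqref{green} and \eqref{Q},
\[
\int_{\bbS^{n+1}_+}\rho\,\mathcal LZ_0=\int_{\bbS^n}v\,\si_{k-1}(W[u])=0.
\]
The Fredholm alternative therefore provides $Z\in C^\infty(\bbS^{n+1}_+)$ with
\[
\mathcal LZ=0,\qquad Z|_{\bbS^n}=v.
\]
Apply \eqref{flux} to $U+tZ$ and differentiate twice at $t=0$. This gives
\[
k\,Q_u(v,v)=\int_{\bbS^{n+1}_+}\rho\;d^2\si_{k+1}(W[U])(W[Z],W[Z]).
\]
The equation $\mathcal LZ=0$ says that $d\si_k(W[U])W[Z]=0$. So the integrand is non-positive by Proposition~\ref{pointwise}.

For general $u$, this proves \eqref{weakAF} for the functions $u_\ep$ of Corollary~\ref{smoothing}. For $v,w\in C^2(\bbS^n)$, the symmetry of $V$ gives
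\[
Q_{u_\ep}(v,w)-Q_u(v,w)=\sum_{i=0}^{k-2}V(u_\ep-u,v,w,u_\ep[i],u[k-2-i]).
\]
The right-hand side is bounded by a constant times $\max|u_\ep-u|$, and we may let $\ep\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{AF}]
We first show that $L_uv=0$ implies that $v$ is linear. For $k=1$ the equation is $\Delta v+nv=0$, so let $k\geq2$. If $v$ is not linear, then $W[v]\not\equiv0$, and Lemma~\ref{strict} gives
\[
c:=-V(1,v,v,u[k-2])>0.
\]
The function $u-t$ is admissible for small $t>0$. As $Q_u(v,\cdot)=0$, we have
\[
Q_{u-t}(v,v)=(k-1)ct+O(t^2),\qquad Q_{u-t}(v,1)=O(t).
\]
Since $Q_u(1,1)>0$, this contradicts \eqref{weakAF} for $u-t$.

By Lemma~\ref{weak}, $Q_u\leq0$ on the hyperplane $\mathcal H=\{v:Q_u(v,1)=0\}$. If $v\in\mathcal H$ and $Q_u(v,v)=0$, then $Q_u(v,\cdot)$ vanishes on $\mathcal H$ and on constants, so $L_uv=0$. Hence $Q_u$ is negative definite on $\mathcal H$ modulo linear functions.

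Now let $Q_u(w,w)>0$, and choose $a$ so that $\tilde v=v-aw$ satisfies $Q_u(\tilde v,w)=0$. Then
\[
Q_u(v,w)^2-Q_u(v,v)Q_u(w,w)=-Q_u(\tilde v,\tilde v)\,Q_u(w,w),
\]
which vanishes if $\tilde v$ is linear. If $\tilde v$ is not linear and $Q_u(\tilde v,\tilde v)\geq0$, then $Q_u\geq0$ on the span of $\tilde v$ and $w$. This span is two-dimensional modulo linear functions, so it contains a non-linear element of $\mathcal H$, a contradiction.
\end{proof}

\begin{cor}[Brunn--Minkowski inequality]\label{BM}
The admissible functions with $V(u)>0$ form a convex cone, on which $V^{1/(k+1)}$ is concave.
\end{cor}

\begin{proof}
Let $u_0,u_1$ be two such functions, and put $v=u_1-u_0$ and $u_t=u_0+tv$. For $s\geq0$, the function $\tilde u=u_t+s$ is admissible. Wherever $V(\tilde u)>0$, we have
\begin{equation}\label{second}
\partial_t^2\,V(\tilde u)^{\frac1{k+1}}=k\,V(\tilde u)^{\frac1{k+1}-2}\big(Q_{\tilde u}(\tilde u,\tilde u)Q_{\tilde u}(v,v)-Q_{\tilde u}(v,\tilde u)^2\big),
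\end{equation}
which is non-positive by Theorem~\ref{AF}.

Consider the set of $s\geq0$ such that $V(u_t+s)>0$ for all $t\in[0,1]$. It is open and contains all large $s$. For $s$ in this set, concavity and $\partial_sV(u_t+s)>0$ give $V(u_t+s)\geq\min\{V(u_0),V(u_1)\}$. So the set is also closed, and it contains $s=0$.
\end{proof}

\section{Existence and uniqueness}\label{sec:unique}

Let $\ph$ be as in Theorem~\ref{main}, write $\ph=\binom nk(1+f)$, and put
\[
\ph_t=\binom nk(1+tf),\qquad0\leq t\leq1.
\]
These functions are positive and satisfy \eqref{moments}. Admissible solutions of $\si_k(W[u])=\ph_t$ are smooth by elliptic regularity. The following estimates are known \cite{GM,GMZ}; we recall the short argument.

\begin{lemma}\label{estimates}
The admissible solutions of $\si_k(W[u])=\ph_t$, $0\leq t\leq1$, that are orthogonal to the linear functions are uniformly bounded in every $C^m$ norm, and $W[u]$ stays in a compact subset of $\Gamma_k$. For $t=0$ the only such solution is $u=1$.
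\end{lemma}

\begin{proof}
For $k=1$ the equation is linear, so let $k\geq2$. Put $F=\si_k^{1/k}$, $\psi=\ph_t^{1/k}$, $W=W[u]$ and $H=\tr W$. The Codazzi equation gives
\[
\Delta W_{ij}=\nabla_i\nabla_jH+nW_{ij}-Hg_{ij}.
\]
As $F$ is concave and $1$-homogeneous, $F^{ij}g_{ij}\geq F(I)$. Hence, at a maximum point of $H$,
\[
\Delta\psi\leq F^{ij}\Delta W_{ij}\leq n\psi-F(I)H.
\]
This bounds $H$, and $|W|\leq H$ because $W\in\Gamma_2$. Together with $\si_k(W)\geq\min\ph_t$, this confines $W$ to a compact subset of $\Gamma_k$. Since $u=GH$, the function $u$ is bounded in $C^2$. The Evans--Krylov and Schauder estimates give the higher bounds.

For $t=0$ we have $\psi=F(I)$, so $H\leq n$. Maclaurin's inequality gives $H\geq n$, with equality only if $W=g$. Thus $u=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Fix $\alpha\in(0,1)$. Let $X\subset C^{2,\alpha}(\bbS^n)$ and $Y\subset C^\alpha(\bbS^n)$ be the subspaces orthogonal to the linear functions. By the symmetry of $V$, the polynomial map $u\mapsto\si_k(W[u])$ sends $X$ into $Y$. At a smooth admissible $u$, its derivative $L_u$ is elliptic and self-adjoint, and its kernel in $C^{2,\alpha}(\bbS^n)$ consists of the linear functions by Theorem~\ref{AF}. So $L_u\colon X\to Y$ is an isomorphism.

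By Lemma~\ref{estimates}, the set
\[
\mathcal S=\{(t,u)\in[0,1]\times X:u\text{ is admissible and }\si_k(W[u])=\ph_t\}
\]
is compact. By the implicit function theorem, its projection to $[0,1]$ is a local homeomorphism near each of its points. The number of solutions is therefore finite and independent of $t$. It equals one at $t=0$, hence also at $t=1$.
\end{proof}

\begin{proof}[Proof of formula \eqref{formula}]
Let $u(t)\in X$ be the solution for $\ph_t$. By the implicit function theorem in the complexified spaces, $t\mapsto u(t)$ extends holomorphically to a convex neighborhood of $[0,1]$ in $\mathbb C$. Insert its Taylor series $1+\sum_{m\geq1}t^mw_m$ into the equation, and use
\[
\si_k(I+N)=\sum_{j=0}^k\binom{n-j}{k-j}\si_j(N).
\]
Comparing coefficients gives $w_1=\frac nkGf$ and \eqref{recursion}.

We now use Mittag-Leffler's summation theorem \cite[\S\S4.11, 8.10]{Hardy}. If a function is holomorphic in a domain that is star-shaped about $0$ and has Taylor series $\sum b_mt^m$, then throughout this domain it equals
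\[
\lim_{\delta\downarrow0}\sum_m\frac{b_mt^m}{\Gamma(1+\delta m)}.
\]
Applied to $t\mapsto u(t)(x)$ at $t=1$, for each $x\in\bbS^n$, this is \eqref{formula}.
\end{proof}

\section{The convex case and completion of the proof}\label{completion}

It remains to compare $u_\ph$ with a convex body about whose regularity nothing is assumed. As a multiple of a mixed volume, $V$ extends to differences of support functions, and it is continuous under uniform convergence of support functions \cite[Ch.~5]{Schneider}.

\begin{proof}[Proof of Corollary~\ref{criterion}]
Put $u=u_\ph$. If $W[u]\geq0$, then $u$ is the support function of a convex body whose $k$-th area measure is $\binom nk^{-1}\ph\,d\omega$.

Conversely, let $h$ be the support function of a convex body with this area measure. After a translation, $h\geq0$. For every difference $z$ of support functions,
\begin{equation}\label{same}
V(z,h[k])=\int_{\bbS^n}z\ph=V(z,u[k]).
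\end{equation}
In particular $V(h)>0$. Choose positive smooth support functions $h_j$ with $W[h_j]>0$ that converge uniformly to $h$. They also converge in $H^1(\bbS^n)$.

We claim that $V(u)>0$. Take $c>0$ such that $u-c$ is admissible. By concavity and homogeneity, $d\si_k(A)A'>0$ for $A,A'\in\Gamma_k$. Hence
\[
V(u-c,h_j[k])=\frac1k\int_{\bbS^n}h_j\,L_{h_j}(u-c)\geq0.
\]
In the limit, \eqref{same} gives $V(u)=\int u\ph\geq c\int\ph>0$.

Put $v=h-u$ and $\beta(t)=V(u+tv)^{1/(k+1)}$. By Corollary~\ref{BM} and approximation, $\beta$ is positive and concave on $[0,1]$. By \eqref{same},
\[
\beta(0)^k\beta'(0)=\beta(1)^k\beta'(1)=\int_{\bbS^n}v\ph=\beta(1)^{k+1}-\beta(0)^{k+1}.
\]
The inequality $\beta'(0)\geq\beta(1)-\beta(0)$ now gives $\beta(1)\geq\beta(0)$, and the inequality $\beta'(1)\leq\beta(1)-\beta(0)$ gives $\beta(0)\geq\beta(1)$. So $\int v\ph=0$, and $\beta$ is constant. As in \eqref{second}, it follows that
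\[
Q_u(v,u)=0,\qquad Q_u(v,v)=0.
\]

Since $u$ is smooth, $Q_u$ is continuous on $H^1(\bbS^n)$. By Theorem~\ref{AF} with $w=u$, it is non-positive on the hyperplane $\{Q_u(\cdot,u)=0\}$. Thus $Q_u(v,\cdot)$ vanishes on this hyperplane and on $u$, which means that $L_uv=0$ weakly. Then $v$ is smooth, and it is linear by Theorem~\ref{AF}. Hence $W[u]=W[h]\geq0$, and $u$ is the support function of a translate of the body.
\end{proof}

\end{document}
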